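\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\dy}{\,\mathrm{d}y}
\newcommand{\ds}{\,\mathrm{d}s}
\DeclareMathOperator{\dv}{div}

\title{Smooth compactly supported steady Euler flows in every dimension
via higher order logarithmic Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct $C^\infty$ steady solutions of the incompressible Euler
equations with compact support in $\R^N$, for every $N\ge2$, which are
not localizable, that is, $u\cdot\nabla p\not\equiv0$. This settles the
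existence of smooth compactly supported flows in odd dimensions
$N\ge5$. For $N=3$ it shows that the overdetermined condition behind
Gavrilov's example is not necessary. For $N=2$ it gives $C^\infty$ flows
which are not locally radial. We choose the Bernoulli function so that
the stream function solves an infinite-mass Schr\"odinger equation, with
a nonlinearity that behaves like $-t|\log t|^\alpha$ near zero. For
$\alpha>2$ this term forces compact support and still allows infinite
smoothness. For $N\ge3$ the stream function is a constrained minimizer.
The swirl comes from the Lagrange multipliers, and a Pohozaev identity
gives them the correct sign. For $N=2$ we use the Leray--Schauder degree.
\end{abstract}

\section{Introduction}

The steady motions of an ideal incompressible fluid are the solutions of
\begin{equation}\label{eq:Euler}
 (u\cdot\nabla)u+\nabla p=0,\qquad \dv u=0\qquad\text{in }\R^N .
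\end{equation}
For $N=3$ the same system describes a plasma at rest, with $u$ as the
magnetic field. A basic question is whether such a state can occupy a
bounded region without walls or external forces. There are
obstructions. In $\R^3$, a smooth compactly supported flow is zero if it
is a Beltrami field \cite{Nadirashvili,CC}, or if it is axisymmetric
without swirl \cite{JX}. In even dimensions there are simple examples.
One takes $u=\chi(|x|)Jx$, where $\chi\in C_c^\infty((0,\infty))$ and
$J$ is an orthogonal matrix with $J^2=-\mathrm{Id}$. The first smooth
example in $\R^3$ is due to Gavrilov \cite{Gavrilov}. Constantin, La and
Vicol \cite{CLV} derived it from the Grad--Shafranov equation.

All these examples satisfy
\begin{equation}\label{eq:loc}
 u\cdot\nabla p=0 .
\end{equation}
Such flows are called \emph{localizable}, because $\chi(p)u$ is again a
steady flow for every smooth $\chi$. This is how compact support is
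obtained in \cite{Gavrilov,CLV}. But \eqref{eq:Euler} and \eqref{eq:loc}
form an overdetermined system; see \cite{RS}. The constructions which
avoid \eqref{eq:loc} give limited regularity. Prendergast's equilibrium
in a ball \cite{Prendergast} is only Lipschitz. The flows of
Dom\'inguez-V\'azquez, Enciso and Peralta-Salas \cite{DEP} are piecewise
smooth and discontinuous.

A planar flow is called \emph{locally radial} if it is made of circular
flows on disjoint discs and annuli. Such a flow is localizable.
Sufficient conditions for radial symmetry are given in \cite{GPSY,Ruiz}.
Compactly supported weak solutions which are not locally radial were
found in \cite{GPS,EFRS}. Enciso, Fern\'andez and Ruiz \cite{EFR} then
constructed, for each finite $m$, such a flow of class $C^m$. These works
leave three questions which, as far as we know, have remained open.
\begin{enumerate}
\item[(Q1)] Does \eqref{eq:Euler} have a nonzero solution in
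$C_c^\infty$ when $N\ge5$ is odd? (See \cite{EPT,RS}.)
\item[(Q2)] Is there a solution in $C_c^\infty(\R^3)$ which is not
localizable?
\item[(Q3)] Is there a solution in $C_c^\infty(\R^2)$ which is not
locally radial?
\end{enumerate}
We prove that the answer to all three is yes.

The idea comes from a recent paper of Huang, Li, Luo and Zhang
\cite{HLLZ}. They studied radial solutions of
\begin{equation}\label{eq:HLLZ}
 -\Delta\psi+V(x)\psi=\psi|\log|\psi||^{\alpha-1}\log|\psi| .
\end{equation}
The quotient of the right-hand side by $\psi$ tends to $-\infty$ as
$\psi\to0$. They showed that this infinite-mass structure controls the
tails of a whole family of approximate solutions, whatever the sign of
$V$, provided $V$ is bounded below. We apply this principle to the stream
function of a flow. In our setting $V$ is made of Lagrange multipliers,
and at first we only know that it is bounded.

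\medskip
\noindent\textbf{Notation.} The disc in $\R^2$ with center $y$ and radius
$\rho$ is $D_\rho(y)$, and $D_\rho=D_\rho(0)$. We write $|\cdot|_s$ for
$L^s$ norms and $\nabla^\perp=(-\partial_2,\partial_1)$. We put
$M_\alpha(t)=t|\log t|^\alpha$ for $t>0$ and $M_\alpha(0)=0$. This
function is strictly increasing on $[0,\mathrm e^{-\alpha}]$. Positive
constants whose values do not matter are called $C$.
\medskip

Let first $N\ge3$. Write $x=(x^1,x^2)\in\R^{k_1+1}\times\R^{k_2+1}$,
where
\begin{equation*}
 (k_1,k_2)=(N-2,0)\ \text{ if $N$ is odd},\qquad
 (k_1,k_2)=(N-3,1)\ \text{ if $N$ is even}.
\end{equation*}
If $k_i>0$, the $i$th factor has even dimension. We fix a matrix $J$ as
above on this factor and set $r_i=|x^i|$, $e_i=x^i/r_i$ and
$e_i^\perp=Je_i$. If $k_2=0$, we set $r_2=x_N$, $e_2=(0,\ldots,0,1)$ and
$e_2^\perp=0$. For $R>0$ we use the planar variable $y$ and the weight
$w$ given by
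\begin{equation*}
 y=(r_1-R,\,r_2-R),\qquad w(y)=(r_1/R)^{k_1}(r_2/R)^{k_2}.
\end{equation*}
We look for a function $\psi(y)$ and constants $\omega,\sigma_1,\sigma_2$
such that
\begin{equation}\label{eq:GS}
 -\frac1w\dv\Bigl(\frac{\nabla\psi}{w}\Bigr)+V(y)\psi=f(\psi),\qquad
 V=\omega-\frac{\sigma_1}{r_1^2}-\frac{\sigma_2}{r_2^2}.
\end{equation}
This is a weighted form of \eqref{eq:HLLZ}. For $N=3$ and $\sigma_2=0$
it is the Grad--Shafranov equation with linear swirl. With
$F(t)=\int_0^tf(s)\ds$, define
\begin{equation}\label{eq:vp}
 v=(v_1,v_2)=\frac{\nabla^\perp\psi}{w},\qquad
 p=\frac12V\psi^2-F(\psi)-\frac12|v|^2 .
\end{equation}
If $\sigma_1,\sigma_2\ge0$, define also
\begin{equation}\label{eq:u}
 u=\sum_{i=1}^2\Bigl(v_ie_i+\frac{\sqrt{\sigma_i}\,\psi}{r_i}\,e_i^\perp\Bigr).
\end{equation}
The function $f$ is odd and continuous, and it satisfies
\begin{equation}\tag{f1}\label{f1}
 \begin{gathered}
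 f\in C^\infty((0,\infty)),\text{ and there are }\alpha>2
 \text{ and }t_0\in(0,1)\\
 \text{such that }f(t)=-t|\log t|^\alpha\text{ for }0<t\le t_0;
 \end{gathered}
\end{equation}
\begin{equation}\tag{f2}\label{f2}
 |f(t)|\le Ct^{q-1}\text{ for }t\ge1,\text{ for some }q\in(2,4).
\end{equation}
An example is $f(t)=t(\log|t|)^3$, the nonlinearity of \eqref{eq:HLLZ}
with $\alpha=3$.

The first two theorems answer (Q1) and (Q2).

\begin{theorem}\label{thm:existence}
Let $N\ge3$ and $a>0$, and let $f$ satisfy \eqref{f1} and \eqref{f2}.
There are $R_0>L>0$ with the following property. For every $R\ge R_0$,
equation \eqref{eq:GS} has a nonnegative solution
$\psi\in C_c^\infty(D_L)$ with $\int w\psi^2\dy=a$, for some constants
\begin{equation*}
 \omega\in\R,\qquad\sigma_1>0,\qquad
 \sigma_2=0\ \text{ if $N$ is odd},\qquad
 \sigma_2>0\ \text{ if $N$ is even}.
\end{equation*}
The set $\{\psi>0\}$ is connected. The pair $(u,p)$ given by
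\eqref{eq:vp} and \eqref{eq:u}, extended by zero, is a nonzero solution
of \eqref{eq:Euler} of class $C_c^\infty(\R^N)$.
\end{theorem}

\begin{theorem}\label{thm:nonloc}
The flows of Theorem~\ref{thm:existence} are not localizable. If $f$ is
real analytic on $(0,\infty)$, then $u\cdot\nabla p\ne0$ on a dense
subset of the support of $u$.
\end{theorem}

The proof of Theorem~\ref{thm:existence} has to overcome two obstacles.

The first is to have compact support and smoothness at the same time. A
Lipschitz $f$ excludes compact support, by unique continuation. A
sublinear power allows it, but gives only finitely many derivatives. The
higher order logarithm lies between these cases. For $\alpha>2$ it
satisfies the integral condition of the compact support principle
\cite{BBC,PS}, so small tails are exactly zero. On the other hand, we
show that near the zeros of $\psi$
\begin{equation}\label{eq:flat}
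 |\nabla^j\psi|\le C_j\,\psi\,|\log\psi|^{j\alpha/2}\qquad(j\ge1).
\end{equation}
This gives $\psi\in C^\infty$ with no information on the free boundary
$\partial\{\psi>0\}$.

The second is to balance a curved ring. As in \cite{DEP}, we bend a
radial planar solution into a ring of large radius. We do not linearize.
We minimize the energy under constraints which fix the position of the
ring, and we choose them so that their multipliers produce the terms
$\sigma_i/r_i^2$. This resembles the way in which the speed of a vortex
ring arises as a multiplier \cite{FT}. The flow \eqref{eq:u} is real only
if $\sigma_i\ge0$. This sign follows from a Pohozaev identity, of the
type used in \cite{JX} to exclude flows without swirl. We work in a
bounded disc, so the $L^p$ perturbation of \cite{HLLZ} is not needed to
make the energy differentiable.

\begin{remark}
The condition $\alpha>2$ cannot be relaxed. If $0<\alpha\le2$, then
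$\int_0|F(t)|^{-1/2}\,\mathrm dt=\infty$. The strong maximum principle
\cite{Vazquez,PS} then excludes nonzero nonnegative solutions with
compact support.
\end{remark}

We now turn to $N=2$, where there is no swirl. The next theorem answers
(Q3).

\begin{theorem}\label{thm:plane}
For every sufficiently large integer $k$ there is a nonnegative
$\psi\in C_c^\infty(\R^2)$, invariant under the rotation by $2\pi/k$,
such that $\{\psi>0\}$ is connected and $u=\nabla^\perp\psi$ solves
\eqref{eq:Euler} with some $p\in C_c^\infty(\R^2)$. This flow is not
localizable. In particular, it is not locally radial.
\end{theorem}

The geometric setting of the proof is taken from \cite{EFR}. We bifurcate
from a radial flow in a thin annulus, with different nonlinearities on
the two sides of the circle where $\psi$ is maximal. In \cite{EFR} the
stream function vanishes to finite order, and the linearized operator is
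studied in weighted spaces. Our nonlinearities are higher order
logarithms with $\alpha=4$. We use their monotonicity near zero to
compute a Leray--Schauder degree, without differentiating the equation
at the free boundary. Smoothness is then recovered from \eqref{eq:flat}.

\begin{remark}
For $N=3$ our flows are axisymmetric. We make no claim about flows
without symmetry, or about the regularity of the boundary of the support.
\end{remark}

Section~\ref{sec:existence} contains the two local lemmas on the higher
order logarithm, the minimization and the Pohozaev identity. Together
they give Theorem~\ref{thm:existence}. Theorem~\ref{thm:nonloc} is proved
in Section~\ref{sec:nonloc}. Section~\ref{sec:plane} is devoted to planar
flows.

\section{Proof of Theorem \ref{thm:existence}}\label{sec:existence}

The first two lemmas are local, and they are used again in
Section~\ref{sec:plane}. We start with a quantitative form of the compact
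support principle \cite{BBC,PS}.

\begin{lemma}\label{lem:vanishing}
Let $\alpha>2$, $c>0$ and $K\ge0$. There is
$\tau=\tau(\alpha,c,K)\in(0,\mathrm e^{-\alpha}]$ with the following
property. Let $\psi\in C(\overline{D_{1/2}(y_0)})$ satisfy
$0\le\psi\le\tau$. Suppose that in $D_{1/2}(y_0)\cap\{\psi>0\}$ it is of
class $C^2$ and
\begin{equation*}
 \Delta\psi+K|\nabla\psi|\ge cM_\alpha(\psi).
\end{equation*}
Then $\psi(y_0)=0$.
\end{lemma}

\begin{proof}
Let $\beta=2/(\alpha-2)$, so that $\alpha\beta=2\beta+2$. Fix
$d\in(0,1/2]$ with $Kd\le\beta$. Then fix $A>0$ with
$\beta^2A^{2-\alpha}\le c$ and $Ad^{-\beta}\ge\alpha$. Put
\begin{equation*}
 s=|y-y_0|,\qquad z(y)=\exp(-As^{-\beta}),\qquad
 \tau=\exp(-Ad^{-\beta}).
\end{equation*}
With $z(y_0)=0$, the function $z$ is smooth. For $s\le d$,
\begin{equation*}
 \Delta z+K|\nabla z|
 =z\bigl(A^2\beta^2s^{-2\beta-2}-A\beta(\beta-Ks)s^{-\beta-2}\bigr)
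 \le\beta^2A^{2-\alpha}M_\alpha(z)\le cM_\alpha(z).
\end{equation*}
We have $\psi\le z$ for $s=d$. Suppose that $\psi-z$ has a positive
maximum in $D_d(y_0)$. At the maximum point, $0\le z<\psi\le\tau$,
$\nabla\psi=\nabla z$ and $\Delta\psi\le\Delta z$. So
$M_\alpha(\psi)\le M_\alpha(z)$ there. This contradicts the strict
monotonicity of $M_\alpha$. Hence $\psi(y_0)\le z(y_0)=0$.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $\Omega\subset\R^2$ be open, $\alpha>0$ and
$b\in C^\infty(\Omega,\R^2)$. Let $G\in C^\infty(\Omega\times(0,\infty))$
and $G(y,0)=0$. Suppose that
\begin{equation*}
 G(y,t)=tP(y,|\log t|)\qquad\text{for }0<t\le t_1,
\end{equation*}
where $t_1\in(0,1)$, and where $P(y,\ell)$ and each of its partial
derivatives are $O(\ell^\alpha)$ as $\ell\to\infty$, locally uniformly in
$y$. If $\psi\in W^{2,3}_{\mathrm{loc}}(\Omega)$ is nonnegative and
\begin{equation*}
 \Delta\psi+b\cdot\nabla\psi=G(y,\psi)\qquad\text{a.e. in }\Omega,
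\end{equation*}
then $\psi\in C^\infty(\Omega)$.
\end{lemma}

\begin{proof}
The function $\psi$ is of class $C^1$, and it is smooth where it is
positive. Let $\psi(y_0)=0$. Choose $D_{2d}(y_0)\Subset\Omega$ on which
$\psi\le\min\{t_1/2,\mathrm e^{-\alpha}\}$. For $y\in D_d(y_0)$ with
$\psi(y)>0$, put
\begin{equation*}
 t=\psi(y),\qquad\rho=|\log t|^{-\alpha/2},\qquad
 \Psi(z)=t^{-1}\psi(y+\rho z).
\end{equation*}
By continuity, there is a disc $D'\subset D_d(y_0)$ centered at $y_0$
such that $4\rho\le d$ for all such $y\in D'$. From now on $y\in D'$, and
the constants do not depend on $y$.

For $0\le s\le\mathrm e^{-\alpha}$ we have
\begin{equation*}
 M_\alpha(s)\le(s+t)|\log t|^\alpha .
\end{equation*}
Indeed, $M_\alpha(s)\le M_\alpha(t)$ if $s\le t$, and
$|\log s|\le|\log t|$ if $s\ge t$. Therefore
\begin{equation}\label{eq:rescaled}
 \Delta\Psi+\rho\,b(y+\rho z)\cdot\nabla\Psi
 =\rho^2t^{-1}G(y+\rho z,t\Psi)\qquad\text{in }D_4,
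\end{equation}
and the right-hand side is at most $C(1+\Psi)$ in absolute value. So
$1+\Psi$ is a positive solution of a homogeneous linear equation with
uniformly bounded coefficients. Its value at the origin is $2$. Harnack's
inequality \cite[Theorem~8.20]{GT} gives $\Psi\le C$ in $D_1$. Interior
$W^{2,3}$ estimates give $|\nabla\Psi|\le C$ in $D_{1/2}$. Hence
$1/2\le\Psi\le2$ in a disc $D_\delta$, with $\delta$ independent of $y$.

In $D_\delta$ the right-hand side of \eqref{eq:rescaled} equals
\begin{equation*}
 \Psi\,|\log t|^{-\alpha}P\bigl(y+\rho z,|\log t|-\log\Psi\bigr).
\end{equation*}
This is a smooth function of $(z,\Psi)\in D_\delta\times[1/2,2]$, and
each of its derivatives is bounded independently of $y$. Repeated use of
the Schauder estimates gives $|\nabla^j\Psi(0)|\le C_j$. This is
\eqref{eq:flat}. In particular,
\begin{equation*}
 |\nabla^j\psi|\le C_j'\,\psi^{3/4}\qquad
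 \text{in }D'\cap\{\psi>0\},\quad j\ge0 .
\end{equation*}
The case $j=1$ shows that $\psi^{1/4}$ is Lipschitz in $D'$. So
$|\nabla^j\psi(y)|\le C_j''|y-y_1|^3$ whenever $y,y_1\in D'$ and
$\psi(y)>0=\psi(y_1)$. Thus $\nabla^j\psi$, extended by zero to
$\{\psi=0\}$, is differentiable at every such $y_1$, with derivative
zero. By induction on $j$, $\psi\in C^\infty(D')$.
\end{proof}

For the rest of this section, $f$ and $a$ are as in
Theorem~\ref{thm:existence}. As in \cite[Lemma~2.1]{HLLZ}, the
monotonicity of the logarithm gives
$-F(t)\ge\frac12t^2|\log|t||^\alpha=\frac12|f(t)t|$ for $0<|t|\le t_0$.
For $|t|\ge t_0$ we have $|F(t)|+|f(t)t|\le C|t|^q$. Hence, for all $t$,
\begin{equation}\label{eq:fF}
 F(t)\le C|t|^q,\qquad |f(t)t|\le-2F(t)+C|t|^q,\qquad
 |f(t)|\le C(1+|t|^{q-1}).
\end{equation}
We also use the Gagliardo--Nirenberg inequality
\begin{equation}\label{eq:GN}
 |\phi|_q^q\le C|\phi|_2^2\,|\nabla\phi|_2^{q-2},\qquad\phi\in H^1(\R^2).
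\end{equation}

We first study the limit problem $R=\infty$. For $L\ge1$, let
\begin{equation*}
 E(\phi)=\int_{D_L}\Bigl(\frac12|\nabla\phi|^2-F(\phi)\Bigr)\dy,\qquad
 c_L=\inf\{E(\phi):\phi\in H_0^1(D_L),\ |\phi|_2^2=a\}.
\end{equation*}
For related problems in the whole space see \cite{MS}. Since $q-2<2$,
\eqref{eq:fF} and \eqref{eq:GN} give
\begin{equation}\label{eq:coercive}
 E(\phi)\ge\frac14|\nabla\phi|_2^2-C\qquad\text{if }|\phi|_2^2=a,
\end{equation}
with $C$ independent of $L$. By the direct method, $c_L$ is attained. If
$\phi$ is a minimizer, so is the Schwarz rearrangement of $|\phi|$.

\begin{lemma}\label{lem:flat}
There is $L>3$ with the following property. If $\phi\ge0$ is a minimizer
for $c_L$ and $\int y\,\phi^2\dy=0$, then $\phi$ is radial and
nonincreasing, and $\phi(y)=0$ for $|y|\ge L-2$.
\end{lemma}

\begin{proof}
\emph{Step 1: radial minimizers.} Let $L\ge1$, and let $\phi\ge0$ be a
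radial nonincreasing minimizer. Since $c_L\le c_1$, \eqref{eq:coercive}
and \eqref{eq:GN} bound $|\nabla\phi|_2$ and $|\phi|_q$ independently of
$L$. Also $-\int F(\phi)\dy\le c_1$. So $\int|f(\phi)\phi|\dy\le C$ by
\eqref{eq:fF}. For some $\mu\in\R$,
\begin{equation*}
 -\Delta\phi+\mu\phi=f(\phi)\qquad\text{in }D_L .
\end{equation*}
Thus $\phi\in C^1(\overline{D_L})$, and $\phi$ is smooth where it is
positive. Testing with $\phi$ gives $|\mu|\le C$, with $C$ independent of
$L$ and $\phi$.

By monotonicity, $\pi|y|^2\phi(y)^2\le a$. So there is $L_0\ge1$,
independent of $L$ and $\phi$, such that
\begin{equation*}
 \phi\le\tau(\alpha,\tfrac12,0),\qquad
 \Delta\phi=\mu\phi+M_\alpha(\phi)\ge\tfrac12M_\alpha(\phi)
 \qquad\text{for }L_0\le|y|<L .
\end{equation*}
Fix $L=L_0+3$. Lemma~\ref{lem:vanishing} gives $\phi=0$ for $|y|=L-2$,
and hence for $|y|\ge L-2$.

Write $\phi=\phi(s)$ with $s=|y|$. We claim that $\phi'(s)<0$ if $s>0$
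and $\phi(s)>0$. Otherwise $s$ is a maximum point of $\phi'$. Then
$\phi'(s)=\phi''(s)=0$ and $f(\phi(s))=\mu\phi(s)$. By uniqueness for the
radial equation, $\phi$ is a positive constant on $[s,L)$. This is
impossible.

\emph{Step 2: general minimizers.} Let $\phi\ge0$ be any minimizer,
extended by zero, and let $\phi^*$ be its Schwarz rearrangement. Then
$\phi^*$ is a minimizer and $|\nabla\phi^*|_2=|\nabla\phi|_2$. The
theorem of Brothers and Ziemer \cite{BZ} states that in this case $\phi$
is a translate of $\phi^*$, provided
$\{\nabla\phi^*=0\}\cap\{0<\phi^*<\sup\phi^*\}$ has measure zero. This
set is empty by Step~1. The condition $\int y\,\phi^2\dy=0$ now gives
$\phi=\phi^*$.
\end{proof}

Fix this $L$ and write $D=D_L$. For $R>2L$, set
\begin{equation*}
 \xi_0=1,\qquad \xi_i=\frac R2\Bigl(1-\frac{R^2}{r_i^2}\Bigr)\quad(i=1,2).
\end{equation*}
As $R\to\infty$, we have $w\to1$ and $(\xi_1,\xi_2)\to(y_1,y_2)$ in
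$C^1(\overline D)$. We take $R$ so large that $1/2\le w\le2$ and
$|\nabla\log w|\le1$ in $D$. Define
\begin{equation*}
 \begin{gathered}
 E_R(\psi)=\int_D\Bigl(\frac{|\nabla\psi|^2}{2w}-wF(\psi)\Bigr)\dy,\\
 \mathcal M_R=\Bigl\{\psi\in H_0^1(D):
       \int_Dw\,\xi_i\,\psi^2\dy=a\,\delta_{i0},\ i=0,1,2\Bigr\}.
 \end{gathered}
\end{equation*}
By \eqref{eq:fF}, $E_R$ is of class $C^1$ on $H_0^1(D)$.

\begin{lemma}\label{lem:minimizer}
For all large $R$, $E_R$ has a nonnegative minimizer $\psi_R$ on
$\mathcal M_R$. It belongs to $W^{2,3}(D)$ and solves \eqref{eq:GS} in
$D$ for some real $\omega,\sigma_1,\sigma_2$. The potential satisfies
$|V|\le C$ in $D$, with $C$ independent of $R$. Every sequence
$R_n\to\infty$ has a subsequence along which $\psi_{R_n}$ converges
uniformly to a function $\phi$ as in Lemma~\ref{lem:flat}.
\end{lemma}

\begin{proof}
\emph{Step 1: an upper bound.} Let $\phi\ge0$ be a radial minimizer for
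$c_L$. We look for an element of $\mathcal M_R$ of the form
$\phi_R=\phi\,(1+\sum_{j=0}^2b_j\xi_j)^{1/2}$. The constraints become
\begin{equation*}
 \sum_{j=0}^2b_j\int_Dw\,\xi_i\xi_j\phi^2\dy
 =a\,\delta_{i0}-\int_Dw\,\xi_i\phi^2\dy,\qquad i=0,1,2 .
\end{equation*}
The right-hand sides tend to zero. The matrix tends to the Gram matrix of
$1,y_1,y_2$ in $L^2(\phi^2\mathrm dy)$, which is invertible. So the
system is solvable for large $R$, and $b_j\to0$. Thus
$\phi_R\in\mathcal M_R$ and $\phi_R\to\phi$ in $H_0^1(D)$. This gives
\begin{equation}\label{eq:upper}
 \limsup_{R\to\infty}\ \inf_{\mathcal M_R}E_R\le c_L .
\end{equation}

\emph{Step 2: minimizers and their limits.} By \eqref{eq:fF} and
\eqref{eq:GN}, $E_R(\psi)\ge\frac18|\nabla\psi|_2^2-C$ on $\mathcal M_R$.
The set $\mathcal M_R$ is weakly closed. So a minimizer $\psi_R$ exists,
and we may replace it by $|\psi_R|$. By \eqref{eq:upper}, the family
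$\{\psi_R\}$ is bounded in $H_0^1(D)$. Let $R_n\to\infty$. Along a
subsequence, $\psi_{R_n}$ converges to some $\phi\ge0$, weakly in
$H_0^1(D)$ and strongly in $L^s(D)$ for all $s<\infty$. Then
$|\phi|_2^2=a$, $\int y\,\phi^2\dy=0$ and $E(\phi)\le c_L$. So
Lemma~\ref{lem:flat} applies to $\phi$.

\emph{Step 3: the multipliers.} Let $\Gamma_R$ be the matrix with entries
$\int_Dw\,\xi_i\xi_j\psi_R^2\dy$. By Step~2, all limit points of
$\Gamma_R$ as $R\to\infty$ are invertible. So $\Gamma_R^{-1}$ exists and
is bounded for large $R$. In particular, the derivatives of the three
constraints are independent at $\psi_R$. Hence there are
$\mu_0,\mu_1,\mu_2\in\R$ with
\begin{equation*}
 -\dv\Bigl(\frac{\nabla\psi_R}{w}\Bigr)+wV\psi_R=wf(\psi_R),\qquad
 V=\sum_{j=0}^2\mu_j\xi_j .
\end{equation*}
This is \eqref{eq:GS} with $\sigma_i=\mu_iR^3/2$. We test with
$\xi_i\psi_R$ and use the $H_0^1$ bound. This shows that the vector
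$\Gamma_R(\mu_0,\mu_1,\mu_2)^{\mathsf T}$ is bounded. So the $\mu_j$ are
bounded, and $|V|\le C$. Finally, $V\psi_R-f(\psi_R)$ is bounded in
$L^3(D)$. By elliptic estimates, $\psi_R$ is bounded in $W^{2,3}(D)$. So
the convergence in Step~2 is uniform.
\end{proof}

The signs of $\sigma_1$ and $\sigma_2$ are still unknown. The next lemma
determines them once the support is compact.

\begin{lemma}\label{lem:Pohozaev}
Let $\psi\in C_c^\infty(D)$ solve \eqref{eq:GS} with real
$\omega,\sigma_1,\sigma_2$, and define $v$ and $p$ by \eqref{eq:vp}. Then
$p\in C_c^\infty(D)$ and, for $i=1,2$,
\begin{equation}\label{eq:momentum}
 v\cdot\nabla v_i+\partial_ip=\sigma_i\,r_i^{-3}\psi^2,
\end{equation}
\begin{equation}\label{eq:Pohozaev}
 \sigma_i\int_Dw\,r_i^{-k_i-3}\psi^2\dy
 =k_i\int_Dw\,r_i^{-k_i-1}v_i^2\dy .
\end{equation}
If $\psi\not\equiv0$, then $\sigma_i>0$ when $k_i>0$, and $\sigma_i=0$
when $k_i=0$.
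\end{lemma}

\begin{proof}
By \eqref{eq:GS},
$\partial_1v_2-\partial_2v_1=\dv(w^{-1}\nabla\psi)=w(V\psi-f(\psi))$.
Also $(-v_2,v_1)=-w^{-1}\nabla\psi$. Therefore
\begin{equation*}
 v\cdot\nabla v_i=\tfrac12\partial_i|v|^2-(V\psi-f(\psi))\partial_i\psi .
\end{equation*}
The function $p$ is of class $C^1$, and
\begin{equation*}
 \partial_ip=(V\psi-f(\psi))\partial_i\psi
 +\sigma_ir_i^{-3}\psi^2-\tfrac12\partial_i|v|^2 .
\end{equation*}
The sum of these identities is \eqref{eq:momentum}. It shows that
$\nabla p$ is smooth.

Multiply \eqref{eq:momentum} by $wr_i^{-k_i}$ and integrate. This factor
does not depend on $y_i$, so the pressure term disappears. Since
$\dv(wv)=0$,
\begin{equation*}
 \int_Dw\,r_i^{-k_i}\,v\cdot\nabla v_i\dy
 =-\int_Dw\,v_i\,v\cdot\nabla(r_i^{-k_i})\dy
 =k_i\int_Dw\,r_i^{-k_i-1}v_i^2\dy .
\end{equation*}
This proves \eqref{eq:Pohozaev}. If $\psi\not\equiv0$, neither partial
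derivative of $\psi$ vanishes identically. So both integrals in
\eqref{eq:Pohozaev} are positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
Let $\psi=\psi_R$. We write \eqref{eq:GS} as
\begin{equation}\label{eq:nondiv}
 \Delta\psi-\nabla\log w\cdot\nabla\psi=w^2(V\psi-f(\psi)).
\end{equation}

\emph{Compact support.} Since $|V|\le C$, there is
$0<\tau_0\le\tau(\alpha,\frac18,1)$, independent of $R$, such that
\begin{equation}\label{eq:sub}
 \Delta\psi+|\nabla\psi|\ge\tfrac18M_\alpha(\psi)
 \qquad\text{where }0<\psi\le\tau_0 .
\end{equation}
By Lemma~\ref{lem:minimizer}, for each large $R$ there is $\phi$ as in
Lemma~\ref{lem:flat} with $|\psi-\phi|_\infty<\tau_0/2$. Then
$\psi\le\tau_0$ for $|y|\ge L-2$. Lemma~\ref{lem:vanishing} gives
$\psi=0$ on the circle $|y|=L-1$.

By \eqref{eq:sub}, $\psi$ has no local maximum with value in
$(0,\tau_0]$. So each component of $\{\psi>0\}$ contains a point where
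$\psi>\tau_0$. This point lies in the disc $\{\phi>\tau_0/2\}$, and
$\psi>0$ in this disc. Hence $\{\psi>0\}$ is connected. It contains the
origin and misses the circle $|y|=L-1$. So it is contained in $D_{L-1}$.

\emph{Smoothness.} Lemma~\ref{lem:smooth} applies to \eqref{eq:nondiv}
with $P(y,\ell)=w^2(V+\ell^\alpha)$. Thus $\psi\in C_c^\infty(D)$.
Lemma~\ref{lem:Pohozaev} gives the stated signs of $\sigma_1$ and
$\sigma_2$. Since $r_i\ge R-L>0$ on $D$, the fields $u$ and $p$ belong to
$C_c^\infty(\R^N)$. Moreover $u\ne0$ where $\psi>0$.

\emph{The Euler equations.} Put $s_i=\sqrt{\sigma_i}\,\psi/r_i$. If
$k_2=0$, then $s_2=0$. We have $\dv(v_ie_i)=w^{-1}\partial_i(wv_i)$ and
$\dv(s_ie_i^\perp)=0$. So $\dv u=0$. If $k_i>0$, then
\begin{equation*}
 (e_i^\perp\cdot\nabla)e_i=r_i^{-1}e_i^\perp,\qquad
 (e_i^\perp\cdot\nabla)e_i^\perp=-r_i^{-1}e_i .
\end{equation*}
All other derivatives of $e_1,e_1^\perp,e_2,e_2^\perp$ along these fields
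vanish. Functions of $y$ are constant along $e_1^\perp$ and $e_2^\perp$.
Therefore
\begin{equation*}
 (u\cdot\nabla)u+\nabla p
 =\sum_{i=1}^2\Bigl(v\cdot\nabla v_i-\frac{s_i^2}{r_i}+\partial_ip\Bigr)e_i
 +\sum_{i=1}^2\frac{v\cdot\nabla(r_is_i)}{r_i}\,e_i^\perp .
\end{equation*}
The first sum is zero by \eqref{eq:momentum}. The second one is zero
because $v\cdot\nabla\psi=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:nonloc}}\label{sec:nonloc}

For a localizable flow, the identity \eqref{eq:Pohozaev} can be
restricted to any range of values of $\psi$. We show that the swirl is
too weak for this near the free boundary. Let $\psi$, $v$, $p$ and $u$ be
as in Theorem~\ref{thm:existence}. Note that
$u\cdot\nabla_xp=v\cdot\nabla_yp$.

\begin{lemma}\label{lem:localized}
Suppose that $v\cdot\nabla p\equiv0$. Then, for every
$\chi\in C^\infty(\R)$,
\begin{equation}\label{eq:localized}
 \sigma_1\int_D\chi(\psi)\,w\,r_1^{-k_1-3}\psi^2\dy
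 =k_1\int_D\chi(\psi)\,w\,r_1^{-k_1-1}v_1^2\dy .
\end{equation}
\end{lemma}

\begin{proof}
The curl of $\chi(\psi)\nabla p$ equals
$\chi'(\psi)\,w\,v\cdot\nabla p=0$. So
$\chi(\psi)\nabla p=\nabla\widetilde p$ in $D$ for some smooth
$\widetilde p$. This function is constant near $\partial D$, and we may
take the constant to be zero. Multiply \eqref{eq:momentum} with $i=1$ by
$\chi(\psi)wr_1^{-k_1}$ and integrate. The pressure term is
$\int_Dwr_1^{-k_1}\partial_1\widetilde p\dy=0$. Since
$\dv(\chi(\psi)wv)=0$, the other term on the left can be integrated by
parts as in Lemma~\ref{lem:Pohozaev}. This gives \eqref{eq:localized}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonloc}]
Suppose that $u$ is localizable, and let $t>0$. We apply
\eqref{eq:localized} with $0\le\chi\le1$, $\chi=1$ on $[0,t]$ and
$\chi=0$ on $[2t,\infty)$. Since $v_1=-\partial_2\psi/w$ and $k_1>0$, we
get
\begin{equation*}
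 \int_D|\partial_2\min\{\psi,t\}|^2\dy\le Ct^2\,|\{0<\psi<2t\}|,
\end{equation*}
with $C$ independent of $t$. The Poincar\'e inequality in the variable
$y_2$ gives
\begin{equation*}
 t^2|\{\psi\ge t\}|\le\int_D\min\{\psi,t\}^2\dy
 \le C\int_D|\partial_2\min\{\psi,t\}|^2\dy .
\end{equation*}
So $|\{\psi\ge t\}|\le C|\{0<\psi<2t\}|$. As $t\to0^+$, the left-hand
side tends to $|\{\psi>0\}|>0$ and the right-hand side tends to zero.
This contradiction shows that $v\cdot\nabla p\not\equiv0$.

Now let $f$ be real analytic on $(0,\infty)$. By analytic regularity for
\eqref{eq:nondiv}, $v\cdot\nabla p$ is real analytic in the connected set
$\{\psi>0\}$. It vanishes outside this set, so it does not vanish
identically in it. Hence it is nonzero on a dense subset of $\{\psi>0\}$.
Finally, $u\ne0$ exactly where $\psi>0$.
\end{proof}

\section{Planar flows and the Leray--Schauder degree}\label{sec:plane}

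We first build a family of radial flows. Fix an even
$U\in C^\infty(\R)$ with $U=0$ for $|s|\ge1$, $U'<0$ on $(0,1)$ and
\begin{equation*}
 U(s)=1-\frac{s^2}2\quad\Bigl(|s|\le\frac12\Bigr),\qquad
 U(s)=\exp\Bigl(-\frac1{1-|s|}\Bigr)\quad\Bigl(\frac34\le|s|<1\Bigr).
\end{equation*}
In this section $r=R+s$, and $R$ is large. The function
\begin{equation*}
 T_R(s)=1-\frac{r^2-R^2}4+\frac{R^2}2\log\frac rR
\end{equation*}
satisfies $T_R''+T_R'/r=-1$, $T_R(0)=1$ and $T_R'(0)=0$. It tends to
$1-s^2/2$ in $C^\infty([-1,1])$ as $R\to\infty$. Fix
$\eta\in C_c^\infty((-\frac12,\frac12))$ with $\eta=1$ on
$[-\frac14,\frac14]$, and put $U_R=U+\eta(T_R-U)$. Then $U_R\to U$ in
$C^\infty$. For large $R$ we have $sU_R'(s)<0$ when $0<|s|<1$. So we can
define two functions $g_R^\pm$ on $[0,1]$ by
\begin{equation}\label{eq:g}
 g_R^\pm(U_R(s))=U_R''(s)+\frac{U_R'(s)}r,\qquad 0\le\pm s\le1 .
\end{equation}
We extend them by $-1$ for $t\ge1$, and then as odd functions. Let
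$t_*=U(1/8)$. For large $R$,
\begin{equation}\label{eq:ridge}
 g_R^+(t)=g_R^-(t)=-1\quad(t\ge t_*),\qquad
 U_R(s)\ge t_*+\tfrac1{256}\quad(|s|\le\tfrac1{16}).
\end{equation}
For $0<t\le\mathrm e^{-4}$ and $\ell=|\log t|$, a direct computation
gives
\begin{equation}\label{eq:g-small}
 g_R^\pm(t)=t\Bigl(\ell^4-2\ell^3\mp\frac{\ell^2}{R\pm(1-1/\ell)}\Bigr).
\end{equation}
Thus $g_R^\pm(t)$ is bounded and continuous in $(R,t)$, and it is smooth
for $t\ne0$. By \eqref{eq:g-small}, $(g_R^\pm)'(t)=\ell^4+O(\ell^3)$ as
$t\to0^+$. So there are $C_0,\tau_1>0$, independent of large $R$, with
\begin{equation}\label{eq:g-bounds}
 (g_R^\pm)'(t)\ge-C_0\quad(t\ne0),\qquad
 g_R^\pm(t)\ge\tfrac12M_4(t)\quad(0\le t\le\tau_1).
\end{equation}
Put $g_R(s,t)=g_R^+(t)$ for $s\ge0$ and $g_R(s,t)=g_R^-(t)$ for $s<0$.

Let $k\ge3$ be an integer and $\T=\R/2\pi\mathbb Z$. Through
$s=|x|-R$ and $\theta=k\arg x$, functions on $\Omega=(-2,2)\times\T$ are
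identified with $k$-fold symmetric functions on an annulus. The Laplacian
becomes
$\Delta_R=\partial_s^2+r^{-1}\partial_s+k^2r^{-2}\partial_\theta^2$. All
functions on $\Omega$ below are even in $\theta$. We study the problem
\begin{equation}\label{eq:planar}
 \Delta_R\psi=g_R(s,\psi)\quad\text{in }\Omega,\qquad
 \psi=0\quad\text{on }\partial\Omega .
\end{equation}
By \eqref{eq:g}, $U_R$ is a solution.

For $|s|<1$, let $Q_R(s)=\partial_tg_R(s,U_R(s))$. Then $Q_R=0$ on
$[-\frac14,\frac14]$. Differentiating \eqref{eq:g}, we get
\begin{equation}\label{eq:translation}
 Q_RU_R'=U_R'''+\frac{U_R''}r-\frac{U_R'}{r^2}.
\end{equation}
Let $Q=U'''/U'$, with $Q(0)=0$. For $|s|\ge3/4$ and $\ell=(1-|s|)^{-1}$
we have $Q=\ell^4-6\ell^3+6\ell^2$ and $U''/U'=O(\ell^2)$. So
\eqref{eq:translation} gives
\begin{equation}\label{eq:Q}
 \lim_{|s|\to1}(1-|s|)^4Q(s)=1,\qquad
 \lim_{R\to\infty}\ \sup_{|s|<1}(1-|s|)^4|Q_R(s)-Q(s)|=0 .
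\end{equation}
Let $\Omega_0=(-1,1)\times\T$ and
\begin{equation*}
 \mathcal H=\{h\in H^1(\Omega_0):(1-|s|)^{-2}h\in L^2(\Omega_0)\}.
\end{equation*}
Cut-off functions in $s$ show that $C_c^\infty(\Omega_0)$ is dense in
$\mathcal H$. So, after extension by zero,
$\mathcal H\subset H_0^1(\Omega)$. Let $\mathcal A_R$ be the self-adjoint
operator $-\Delta_R+Q_R$ in $L^2(\Omega_0,r\ds\,\mathrm d\theta)$ with
form domain $\mathcal H$. It has compact resolvent.

\begin{lemma}\label{lem:spectrum}
There is $\gamma>0$ such that the following holds for all large $k$, with
$R_1=k/(2\gamma)$ and $R_2=3k/(2\gamma)$.
\begin{enumerate}
\item[(i)] For $R\in[R_1,R_2]$, every element of $\ker\mathcal A_R$ is a
multiple of $h_R(s)\cos\theta$, where $h_R>0$ on $(-1,1)$.
\item[(ii)] The operators $\mathcal A_{R_1}$ and $\mathcal A_{R_2}$ have
trivial kernel. They have two and three negative eigenvalues,
respectively, counted with multiplicity.
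\end{enumerate}
\end{lemma}

\begin{proof}
On functions $h(s)\cos j\theta$, the operator $\mathcal A_R$ acts as
\begin{equation}\label{eq:mode}
 h\longmapsto-h''-\frac{h'}r+\Bigl(Q_R+\frac{m^2}{r^2}\Bigr)h,
\end{equation}
with $m=jk$. For any $m\ge0$, let $\nu_1(R,m)\le\nu_2(R,m)\le\cdots$ be
the eigenvalues of \eqref{eq:mode}. Let $\nu_1\le\nu_2\le\cdots$ be those
of $h\mapsto-h''+Qh$. In both cases the form domain consists of the
elements of $\mathcal H$ which do not depend on $\theta$. The first
eigenvalues are simple, with positive eigenfunctions.

\emph{Step 1: the limit operator.} The function $U'$ is an eigenfunction
with eigenvalue zero. It changes sign, so $\nu_1=-\gamma^2$ for some
$\gamma>0$. For smooth $h$ with compact support in
$(-1,1)\setminus\{0\}$,
\begin{equation*}
 \int_{-1}^1(h'^2+Qh^2)\ds=\int_{-1}^1U'^2\,\bigl|(h/U')'\bigr|^2\ds\ge0 .
\end{equation*}
By density, the form is nonnegative on the hyperplane $\{h(0)=0\}$. So
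$\nu_2=0$. If $h$ is another element of the kernel, the Wronskian
$hU''-h'U'$ is constant. Its integral over $(1-\delta,1)$ is
$o(\delta)$, since $h,h'\in L^2$ and $U$ is flat at $1$. So the Wronskian
vanishes, and $h$ is a multiple of $U'$. Thus $\nu_3>0$.

\emph{Step 2: large $R$.} By \eqref{eq:Q} and the min--max principle, for
each fixed $i$,
\begin{equation}\label{eq:nu}
 \nu_i(R,m)=\nu_i+\frac{m^2}{R^2}+o(1)\qquad(R\to\infty),
\end{equation}
uniformly for bounded $m/R$. Also $\nu_i(R,m)$ is strictly increasing in
$m$. By \eqref{eq:translation}, zero is an eigenvalue for $m=1$, with
eigenfunction $U_R'$. By \eqref{eq:nu}, it must be the second one when
$R$ is large. So $\nu_2(R,1)=0$, and
\begin{equation*}
 \nu_2(R,0)<0<\nu_3(R,0),\qquad\nu_2(R,jk)>0\quad(j\ge1).
\end{equation*}
For $R\in[R_1,R_2]$ we have $2\gamma/3\le k/R\le2\gamma$. So, for large
$k$ and all $j\ge2$,
\begin{equation*}
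 \nu_1(R,jk)\ge\nu_1(R,2k)\ge\tfrac79\gamma^2+o(1)>0 .
\end{equation*}
The only eigenvalue of $\mathcal A_R$ which can vanish is therefore
$\nu_1(R,k)$. This proves (i). Finally,
$\nu_1(R_1,k)\to3\gamma^2$ and $\nu_1(R_2,k)\to-\frac59\gamma^2$ as
$k\to\infty$. This proves (ii).
\end{proof}

Fix such a $k$ and let $I=[R_1,R_2]$. Problem \eqref{eq:planar} is not
differentiable in the usual sense, because $g_R$ has infinite slope at
$t=0$. The next lemma shows that $\mathcal A_R$ still plays the role of
the linearization. We call a sequence of measurable functions
$W_n:\Omega\to[-C_0,\infty)$ \emph{$R$-admissible} if $W_n\to Q_R$
locally uniformly in $\Omega_0$ and $W_n\to+\infty$ pointwise for
$|s|>1$.

\begin{lemma}\label{lem:limit}
Let $R^{(n)}\to R$ in $I$ and $\lambda_n\to\lambda$, and let $\{W_n\}$ be
$R$-admissible. Suppose that $h_n\in H_0^1(\Omega)$, $|h_n|_2=1$,
$W_nh_n\in L^2(\Omega)$ and
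\begin{equation*}
 -\Delta_{R^{(n)}}h_n+W_nh_n=\lambda_nh_n\qquad\text{in }\Omega .
\end{equation*}
Then a subsequence converges in $L^2(\Omega)$ to some
$h\in\mathcal H\setminus\{0\}$ with $\mathcal A_Rh=\lambda h$.
\end{lemma}

\begin{proof}
Multiply the equation by $(R^{(n)}+s)h_n$ and integrate. This bounds
$h_n$ in $H_0^1(\Omega)$, and it bounds $\int_\Omega(W_n+C_0)h_n^2$.
Along a subsequence, $h_n\to h$ weakly in $H_0^1(\Omega)$, strongly in
$L^2(\Omega)$ and almost everywhere. By Fatou's lemma, $h=0$ for $|s|>1$
and $\int_{\Omega_0}(Q_R+C_0)h^2<\infty$. So $h\in\mathcal H$ and
$|h|_2=1$. We can pass to the limit in the equation with test functions
in $C_c^\infty(\Omega_0)$. These are dense in $\mathcal H$, so
$\mathcal A_Rh=\lambda h$.
\end{proof}

We use two kinds of admissible sequences. First, let
$Q_{R,n}=\min\{Q_R,n\}$ for $|s|<1$ and $Q_{R,n}=n$ for $|s|\ge1$. Then
$\{Q_{R,n}\}_n$ is $R$-admissible. Second, let
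\begin{equation*}
 \mathcal N_R(\varphi)=g_R(s,U_R+\varphi)-g_R(s,U_R).
\end{equation*}
Suppose that $R^{(n)}\to R$ and $|\varphi_n|_\infty\to0$. Put
\begin{equation}\label{eq:quotient}
 W_n=\frac{\mathcal N_{R^{(n)}}(\varphi_n)}{\varphi_n}
 \quad\text{where }\varphi_n\ne0,\qquad
 W_n=Q_{R,n}\quad\text{where }\varphi_n=0 .
\end{equation}
This sequence is also $R$-admissible. Indeed, $W_n\ge-C_0$ by
\eqref{eq:g-bounds}. On a compact subset of $\Omega_0$, the functions
$U_{R^{(n)}}$ stay away from zero, so the difference quotients converge
uniformly to $Q_R$. For $|s|>1$ we have $U_{R^{(n)}}=0$, and
$g_R^\pm(t)/t\to+\infty$ as $t\to0$, uniformly in $R$.

Let $X$ be the space of continuous functions on $\overline\Omega$ which
are even in $\theta$ and vanish on $\partial\Omega$. Let $\mathcal K_R$
be the inverse of $-\Delta_R$ with Dirichlet conditions. It maps
$L^\infty(\Omega)$ into $W^{2,3}(\Omega)$ and depends continuously on
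$R$. So $(R,\varphi)\mapsto\mathcal K_R\mathcal N_R(\varphi)$ is a
continuous compact map from $I\times X$ into $X$. The function
$U_R+\varphi$ solves \eqref{eq:planar} if and only if
\begin{equation}\label{eq:fixed}
 \varphi+\mathcal K_R\mathcal N_R(\varphi)=0 .
\end{equation}
We now use the classical fact that a change of degree forces
bifurcation \cite{Rabinowitz}.

\begin{lemma}\label{lem:bifurcation}
For every small $\varepsilon>0$ there are $R\in I$ and a solution
$\varphi\in X$ of \eqref{eq:fixed} with $|\varphi|_\infty=\varepsilon$,
whose restriction to $\{|s|<1/16\}$ depends on $\theta$.
\end{lemma}

\begin{proof}
In the first two steps, $R\in\{R_1,R_2\}$, and $i_R$ is the number of
negative eigenvalues of $\mathcal A_R$.

\emph{Step 1: truncated operators.} Consider $-\Delta_R+Q_{R,n}$ in
$\Omega$ with Dirichlet conditions. Since
$\mathcal H\subset H_0^1(\Omega)$ and $Q_{R,n}\le Q_R$ in $\Omega_0$, it
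has at least $i_R$ negative eigenvalues. Suppose that it has $i_R+1$
nonpositive eigenvalues for infinitely many $n$. They lie in $[-C_0,0]$.
Lemma~\ref{lem:limit} then gives $i_R+1$ orthogonal eigenfunctions of
$\mathcal A_R$ with nonpositive eigenvalues. This contradicts
Lemma~\ref{lem:spectrum}. So, for large $n$, the truncated operator is
invertible and has exactly $i_R$ negative eigenvalues.

The operator $\varphi\mapsto\varphi+\mathcal K_R(Q_{R,n}\varphi)$ is
self-adjoint on $H_0^1(\Omega)$ for the inner product defined by
$-\Delta_R$. Its quadratic form is that of $-\Delta_R+Q_{R,n}$. By
elliptic regularity, its generalized eigenspaces for nonpositive
eigenvalues are the same in $X$ and in $H_0^1(\Omega)$. By the
Leray--Schauder index formula, its degree on any ball of $X$ centered at
zero is $(-1)^{i_R}$.

\emph{Step 2: a homotopy.} We claim that, for all large $n$,
\begin{equation*}
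 \varphi+\mathcal K_R\bigl(t\,\mathcal N_R(\varphi)
       +(1-t)Q_{R,n}\varphi\bigr)\ne0
 \qquad\text{if }0<|\varphi|_\infty\le1/n,\quad0\le t\le1 .
\end{equation*}
Otherwise there are zeros $(t_n,\varphi_n)$ for infinitely many $n$.
Define $W_n$ by \eqref{eq:quotient} with $R^{(n)}=R$. The sequence
$t_nW_n+(1-t_n)Q_{R,n}$ is $R$-admissible. We apply Lemma~\ref{lem:limit}
to $\varphi_n/|\varphi_n|_2$ and get $\ker\mathcal A_R\ne\{0\}$. This
contradicts Lemma~\ref{lem:spectrum} and proves the claim. Hence, for
small $\varepsilon$,
\begin{equation*}
 \deg\bigl(\mathrm{Id}+\mathcal K_R\mathcal N_R,\
       \{|\varphi|_\infty<\varepsilon\},\ 0\bigr)=(-1)^{i_R}.
\end{equation*}

\emph{Step 3: conclusion.} This degree is $1$ at $R_1$ and $-1$ at $R_2$.
By homotopy invariance, \eqref{eq:fixed} has a solution with
$|\varphi|_\infty=\varepsilon$ for some $R\in I$. Suppose that, along a
sequence $\varepsilon_n\to0$, such solutions $\varphi_n$ do not depend on
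$\theta$ in $\{|s|<1/16\}$. We may assume that their parameters converge
to some $R\in I$. By Lemma~\ref{lem:limit} and \eqref{eq:quotient}, a
subsequence of $\varphi_n/|\varphi_n|_2$ converges to a nonzero element
of $\ker\mathcal A_R$. This element does not depend on $\theta$ in
$\{|s|<1/16\}$, which contradicts Lemma~\ref{lem:spectrum}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Take $R$ and $\varphi$ from Lemma~\ref{lem:bifurcation}, with
\begin{equation*}
 \varepsilon<\min\bigl\{\tfrac1{256},\ \tfrac12\tau_1,\
       \tau(4,\tfrac12,0)\bigr\}.
\end{equation*}
We regard $\psi=U_R+\varphi$ as a function on the annulus
$\{||x|-R|<2\}$. It belongs to $W^{2,3}$ and solves
$\Delta\psi=g_R(s,\psi)$. By \eqref{eq:ridge},
\begin{equation}\label{eq:middle}
 \Delta\psi=-1\qquad\text{in }\Sigma=\{|s|<1/16\}.
\end{equation}
So $\psi$ is smooth in $\Sigma$ and wherever $\psi\ne0$.

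\emph{Sign and support.} We have $\psi\ge-\varepsilon$. At a negative
minimum, \eqref{eq:g-bounds} would give $\Delta\psi<0$. So $\psi\ge0$.
Since $\psi\le\varepsilon$ for $|s|\ge1$, Lemma~\ref{lem:vanishing} gives
$\psi=0$ for $|s|=3/2$. By \eqref{eq:g-bounds}, $\psi$ has no local
maximum with value in $(0,\tau_1]$. So each component of $\{\psi>0\}$
meets the annulus $\{U_R>\varepsilon\}$, in which $\psi>0$. Hence
$\{\psi>0\}$ is connected and lies in $\{|s|<3/2\}$.

\emph{The Euler equations.} By \eqref{eq:g-small}, Lemma~\ref{lem:smooth}
applies in $\{0<s<2\}$ and in $\{-2<s<0\}$. So the extension of $\psi$ by
zero belongs to $C_c^\infty(\R^2)$. Near every point of $\{\psi>0\}$,
$\Delta\psi$ is a smooth function of $\psi$. At all other points
$\nabla\psi=0$. Thus $\nabla^\perp\psi\cdot\nabla\Delta\psi=0$ in $\R^2$.
It follows that $\Delta\psi\,\nabla\psi=\nabla B$ for some
$B\in C_c^\infty(\R^2)$. For $u=\nabla^\perp\psi$ we have
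$(u\cdot\nabla)u=\frac12\nabla|u|^2-\Delta\psi\,\nabla\psi$. So $u$ and
$p=B-\frac12|u|^2$ solve \eqref{eq:Euler}.

\emph{The flow is not localizable.} Suppose that $u\cdot\nabla p\equiv0$.
Since $u\cdot\nabla B=0$, we get $u\cdot\nabla|u|^2\equiv0$. By
\eqref{eq:middle}, there is a point of $\Sigma$ with $\nabla\psi\ne0$.
Near this point, $|\nabla\psi|=A(\psi)$ for a smooth function $A>0$. Let
$d=\Phi(\psi)$, where $\Phi'=1/A$. Then
\begin{equation*}
 |\nabla d|=1,\qquad\Delta d=-\frac1{A(\psi)}-A'(\psi).
\end{equation*}
So the level curve through this point has constant curvature, and, up to
a constant, $d$ is the signed distance to it. This curve is an arc of a
circle or of a line. Hence $Z\cdot\nabla\psi=0$ near the point, for some
nonzero field $Z(x)=\kappa(-x_2,x_1)+b$ with $\kappa\in\R$ and
$b\in\R^2$. By \eqref{eq:middle}, $Z\cdot\nabla\psi$ is harmonic in
$\Sigma$. So it vanishes in all of $\Sigma$.

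Let $O$ be the rotation by $2\pi/k$. By symmetry, $Z\cdot\nabla\psi$
still vanishes in $\Sigma$ when $b$ is replaced by $Ob$ or $O^2b$. If
$b\ne0$, the vectors $b-Ob$ and $Ob-O^2b$ are independent, because
$k\ge3$. Both are orthogonal to $\nabla\psi$. Then $\nabla\psi=0$ in
$\Sigma$, which contradicts \eqref{eq:middle}. So $b=0$, and $\psi$ is
radial in $\Sigma$. This contradicts Lemma~\ref{lem:bifurcation}. Hence
$u$ is not localizable. A locally radial flow has constant speed along
each streamline and is therefore localizable. So $u$ is not locally
radial.
\end{proof}

\end{document}
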